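\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newtheorem*{proposition}{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}

\title{Approach to equilibrium for the stochastic NLS up to the critical mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the nonlinear Schr\"odinger equation on a torus with friction and space-time white noise, truncated at frequency $N$. For the focusing equation on the circle, confined to an $L^2$ ball, we prove that relaxation to equilibrium is exponential uniformly in $N$ if and only if the untruncated Gibbs measure exists. This covers all powers $2<p<6$, and $p=6$ up to and including the mass of the ground state. Outside this range the relaxation time is at least of order $N^2$. We also prove uniform relaxation for the Wick ordered defocusing equation in two dimensions, for every even power and every coupling. In both cases we establish a logarithmic Sobolev inequality, which survives the limit $N\to\infty$.
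\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The nonlinear Schr\"odinger equation (NLS) for a complex field $u$ on $\T^d=(\R/2\pi\mathbb Z)^d$ is generated by the Hamiltonian
\[
H(u)=\frac12\int_{\T^d}(|\nabla u|^2+|u|^2)\,dx+\frac\lambda p\int_{\T^d}|u|^p\,dx,\qquad p>2. \tag{1.1}
\]
It is called defocusing when $\lambda>0$ and focusing when $\lambda<0$. Its thermal equilibrium is the Gibbs measure, with formal density $e^{-\beta H}$. We take $\beta=1$, which can be arranged by rescaling $u$.

In the defocusing case this measure exists for $d=1$, and for $d=2$ and even $p$ after Wick ordering, see \cite{OT}. In the focusing case one restricts it to a ball $\|u\|_2^2\le B$. For $d=1$ it can then be normalized exactly when
\[
p<6,\qquad\text{or}\qquad p=6\ \text{ and }\ |\lambda|B^2\le 3\pi^2/4. \tag{1.2}
\]
This is due to Lebowitz, Rose and Speer \cite{LRS}, Bourgain \cite{Bo}, and Oh, Sosoe and Tolomeo \cite{OST}, who settled the case of equality. Equality means that $B$ is the mass of the ground state on the line. For $d=2$ the focusing quartic measure does not exist \cite{BS}.

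Contact with a heat bath is modelled by the stochastic NLS
\[
du=-(\nu+i)\nabla H(u)\,dt+\sqrt{2\nu}\,dW, \tag{1.3}
\]
with friction $\nu>0$ and space-time white noise $dW$. Lebowitz, Mounaix and Wang \cite{LMW} truncated (1.3) at frequency $N$ and confined it to a region of bounded energy on which $H$ is convex. They obtained exponential relaxation at a rate independent of $N$, for small $|\lambda|$ in the focusing case. A region of bounded energy carries no Gibbs measure in the limit $N\to\infty$. They therefore discussed two further problems: the focusing equation on an $L^2$ ball for $d=1$, and the Wick ordered equation for $d=2$, where convexity is lost.

In this paper we prove uniform relaxation for both. For the first it holds throughout the range (1.2) and nowhere else. The best previous result is the logarithmic Sobolev inequality of Li, Li and Tolomeo \cite{LLT} for $p\le4$; they leave $p>4$ as an open question.

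The results are stated in sect.~2. In sect.~3 we couple an arbitrary state to the free field by optimal transport. This gives the main estimate for $p<6$ and for $d=2$. The power $p=6$ requires in addition a Hardy inequality, which expresses that thermal fluctuations make a narrow soliton spread. This is the subject of sect.~4. The proofs are completed in sects.~5 and~6, and the truncation is removed in sect.~7.

\section{The truncated dynamics and the Theorems}

Let $P_N$ be the projection onto the frequencies $|n|\le N$ and $E_N$ its range. We regard $E_N$ as a real Euclidean space with $\ip uv=\operatorname{Re}\int u\bar v$. Gradients and divergences of functionals and vector fields refer to this structure. Put $H_N=\frac12\|u\|_{H^1}^2+V_N$ on $\Omega_N$, where
\begin{align*}
d=1:&\qquad \Omega_N=\{u\in E_N:\|u\|_2^2\le B\},&& V_N=\frac\lambda p\int|u|^p,\\
d=2:&\qquad \Omega_N=E_N,&& V_N=\frac\lambda p\int :\!|u|^p\!:\,.
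\end{align*}
Let $\gamma_N$ be the probability measure on $\Omega_N$ with density proportional to $\exp(-\frac12\|u\|_{H^1}^2)$. For $d=2$, Wick ordering is taken with respect to $\gamma_N$. The truncated Gibbs measure and its Dirichlet form are
\[
\mu_N=Z_N^{-1}e^{-V_N}\gamma_N,\qquad D(F)=\int\|\nabla F\|_2^2\,d\mu_N .
\]
We write $S(\rho|\mu)=\int\log(d\rho/d\mu)\,d\rho$ for the relative entropy.

We run (1.3) with $H=H_N$ and normal reflection at $\partial\Omega_N$. The density $g$ of the law with respect to $\mu_N$ solves $\partial_tg+L_Ng=0$, where
\[
L_Ng=-\nu\bigl(\Delta g-\ip{\nabla H_N}{\nabla g}\bigr)-\ip{i\nabla H_N}{\nabla g}
\]
with Neumann boundary conditions. Up to conjugation and normalization this is the Fokker--Planck operator of \cite{LMW}. The field $i\nabla H_N$ is divergence free and preserves both $H_N$ and $\|u\|_2$. Hence the last term is antisymmetric in $L^2(\mu_N)$. Let $\Pi_0$ be the projection onto the constants in that space.

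\begin{theorem}
Assume one of the following:
\begin{enumerate}
\item[(a)] $d=1$, $\lambda<0$, $2<p<6$, $B>0$;
\item[(b)] $d=1$, $\lambda<0$, $p=6$, $0<|\lambda|B^2\le3\pi^2/4$;
\item[(c)] $d=2$, $\lambda>0$, $p\ge4$ even.
\end{enumerate}
Then there is $c>0$ such that, for all $N$ and all bounded Lipschitz $F$ with $\int F^2d\mu_N=1$,
\[
\int F^2\log F^2\,d\mu_N\le\frac2c\,D(F). \tag{2.1}
\]
In case (c) one may replace $\|\nabla F\|_2$ by the smaller norm $\|\nabla F\|_{H^{-1}}$.
\end{theorem}

\begin{corollary}
In cases (a)--(c), for all $N$, $\nu>0$ and $t\ge0$,
\[
\|e^{-tL_N}-\Pi_0\|_{L^2(\mu_N)\to L^2(\mu_N)}\le e^{-c\nu t},
\]
and the law $\rho_t$ of the solution satisfies $S(\rho_t|\mu_N)\le e^{-2c\nu t}S(\rho_0|\mu_N)$.
\end{corollary}

\begin{theorem}
Let $d=1$ and $\lambda<0$, and assume that (1.2) fails. Then there is $C$ such that, for large $N$, the spectral gap of $D$ is at most $CN^{-2}$, and
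\[
\|e^{-tL_N}-\Pi_0\|_{L^2(\mu_N)\to L^2(\mu_N)}\ge1-C(\nu^{1/2}+\nu^{-1/2})\frac{\sqrt t}N .
\]
\end{theorem}

Earlier work on the focusing case reaches $p=4$. Blower, Brett and Doust \cite{BBD} and Li, Li and Tolomeo \cite{LLT} treat $L^2$ balls for $p\le4$, where $H$ becomes convex after a bounded perturbation. For $p=4$ with a soft mass cutoff and coloured noise, a spectral gap is proved in \cite{CFL} and a logarithmic Sobolev inequality in \cite{CFLW}. In \cite[sect.~6]{LMW} a gap on $L^2$ balls is also asserted for $p=6$ and small $|\lambda|$, on grounds of convexity. That argument does not apply for $p>4$: the Hessian in a constant direction is at most $2\pi-|\lambda|\int|u|^{p-2}$, which has no lower bound on the ball uniform in $N$. It is shown in \cite{LLT} that the multiscale Bakry--\'Emery criterion with the heat kernel decomposition also fails for $4<p<6$.

In higher dimensions, Bauerschmidt and Dagallier \cite{BD} proved the logarithmic Sobolev inequality for the real $\varphi^4_2$ and $\varphi^4_3$ measures, using a correlation inequality for one-component quartic models. For $d=2$, exponential mixing of the real gradient dynamics is proved in \cite{TW}, and ergodicity of the complex equation in \cite{CCL}. Our proof of (c) uses no correlation inequality. Unlike \cite{BD}, we obtain no uniformity in the volume and do not treat $d=3$.

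The transport inequality that we start from is Cordero-Erausquin's \cite{C}. Its use for non-convex potentials is in the spirit of Barthe and Kolesnikov \cite{BK}. The reduction to a neighbourhood of the solitons at critical mass is also the strategy of \cite{OST}, where it serves to estimate the partition function. Here it is carried out by integration by parts in phase space.

Throughout, $c$ and $C$ denote positive constants independent of $N$.

\section{Optimal transport and entropy bounds}

Let $F$ be bounded and Lipschitz with $\int F^2d\mu_N=1$. For $d=2$ assume also $\inf F>0$, which by approximation is no restriction in the inequalities we are after. Set
\[
\rho=F^2\mu_N,\qquad s=2\nabla F/F,\qquad I=\int\|s\|_2^2\,d\rho=4D(F),
\]
and let $\E$ denote expectation when $u$ has law $\rho$. Our first aim is the bound
\[
S(\rho|\gamma_N)+\E|V_N(u)|\le C(1+I). \tag{3.1}
\]

\begin{lemma}
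There is a decomposition $u=z+w$, where $z$ has law $\gamma_N$, such that
\[
S(\rho|\gamma_N)+\tfrac12\E\|w\|_{H^1}^2+\E\ip{\nabla V_N(u)}w\le\E\ip sw. \tag{3.2}
\]
\end{lemma}

\begin{proof}
We follow \cite{C}, keeping track of the boundary. Let $\varrho$ and $q$ be the Lebesgue densities of $\rho$ and $\gamma_N$, and let $n=\dim E_N$. By the theorems of Brenier and McCann \cite[Chs.~2, 4]{V}, there is a convex function $\Theta$ on $E_N$ such that $z=\nabla\Theta(u)$ has law $\gamma_N$ and $\varrho(u)=q(z)\det\Theta''(u)$ for $\rho$-almost every $u$. Here $\Theta''$ is the almost everywhere Hessian, whose trace is dominated by the distributional Laplacian. Since $\log\det\Theta''\le\Tr\Theta''-n$ and $\log q$ is quadratic,
\[
\log\frac{\varrho(u)}{q(u)}\le-\ip{\nabla\log q(u)}w-\tfrac12\|w\|_{H^1}^2+\Tr\Theta''-n .
\]
For a compactly supported Lipschitz $\chi\ge0$ vanishing on $\partial\Omega_N$, integration by parts gives
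\[
\E\,\chi\,(\Tr\Theta''-n)\le\E\,\chi\ip{\nabla\log\varrho}w+\E\ip{\nabla\chi}w .
\]
For $d=1$ take $\chi=\min(1,(\sqrt B-\|u\|_2)/\delta)$. As $\|z\|_2\le\sqrt B$, we have $\ip{\nabla\chi}w\le1$, and $\nabla\chi$ vanishes outside a shell whose measure tends to $0$ with $\delta$. For $d=2$ take $\chi\uparrow1$ with $\|\nabla\chi\|_2\le\delta$. In both cases $\delta\to0$ yields $\E(\Tr\Theta''-n)\le\E\ip{\nabla\log\varrho}w$. Finally $\nabla\log(\varrho/q)=s-\nabla V_N$.
\end{proof}

\begin{lemma}
In cases (a) and (b),
\[
S(\rho|\gamma_N)+\E\|w\|_{H^1}^2+\E\|u\|_\infty^4\le C\bigl(1+\sqrt I+\E\|u\|_p^p\bigr). \tag{3.3}
\]
In case (a), (3.1) holds.
\end{lemma}

\begin{proof}
The measure $\gamma_N$ is the truncated free field conditioned on an event whose probability is bounded below. So every moment of $\|z\|_\infty$ is bounded uniformly in $N$. Now (3.3) follows from (3.2) and
\[
\|w\|_2\le2\sqrt B,\qquad|\ip{\nabla V_N(u)}{u-z}|\le C(\|u\|_p^p+\|z\|_p^p),\qquad\|w\|_\infty^4\le C\|w\|_2^2\|w\|_{H^1}^2 .
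\]
If $p<6$, then $\|u\|_p^p\le B\|u\|_\infty^{p-2}\le\delta\|u\|_\infty^4+C_\delta$ for every $\delta>0$. The last term of (3.3) is thus absorbed, and (3.1) follows.
\end{proof}

\begin{lemma}
In case (c), (3.1) holds with $I$ replaced by $\E\|s\|_{H^{-1}}^2$.
\end{lemma}

\begin{proof}
The binomial formula for Wick powers gives
\[
V_N(z+w)=\frac\lambda p\|w\|_p^p+\sum_{r<p}V^{(r)},\qquad
\ip{\nabla V_N(z+w)}w=\lambda\|w\|_p^p+\sum_{r<p}rV^{(r)} .
\]
Here $V^{(r)}$ is a linear combination of integrals $\int:\!z^j\bar z^k\!:M$, where $j+k=p-r$ and $M$ is a monomial of degree $r$ in $w,\bar w$. We use the standard fact that, for every $\alpha>0$, all moments of $\|:\!z^j\bar z^k\!:\|_{W^{-\alpha,p}}$ are bounded uniformly in $N$. (The $n$th Fourier coefficient has variance $O((1+|n|)^{\alpha-2})$, and one applies Gaussian hypercontractivity; cf.\ \cite{OT}.)

Let $A=1+\|w\|_{H^1}^2+\|w\|_p^p$ and $p'=p/(p-1)<2$. By H\"older's inequality and the embedding of $H^1(\T^2)$ in every $L^q$, $q<\infty$,
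\[
\|M\|_{p'}\le CA^{(p-1)/p},\qquad\|M\|_{W^{1,p'}}\le CA^{(p-1)/2}.
\]
For small $\alpha$, interpolation gives $\|M\|_{W^{\alpha,p'}}\le CA^\vartheta$ with $\vartheta<1$. Hence $\E|V^{(r)}|\le\delta\,\E A+C_\delta$ for every $\delta>0$, and (3.2) becomes
\[
S(\rho|\gamma_N)+c\,\E A\le C+(\E\|s\|_{H^{-1}}^2)^{1/2}(\E A)^{1/2}.
\]
Since $\E|V_N|\le C\,\E A$, the lemma follows.
\end{proof}

\section{Narrow solitons and a Hardy inequality}

For $p=6$ the last term of (3.3) cannot be absorbed. We control it by the following estimate.

\begin{proposition}
In case (b) there are $c,R_0>0$ such that, for all $N$, all $R\ge R_0$ and all Lipschitz $F$ vanishing outside $\{R^2\le\|u\|_6^6\le e^2R^2\}$,
\[
D(F)\ge cR^2\int F^2d\mu_N .
\]
\end{proposition}

The mechanism is as follows. A state that violates the inequality must be close to a soliton of width about $1/R$. The thermal background holds a mass of order $1/R$ at least, so the soliton is slightly below critical mass and is driven to spread.

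The proof occupies the rest of this section. We argue by contradiction, and consider a sequence of triples $(N,R,F)$ with $\int F^2d\mu_N=1$, $R\to\infty$ and $I=o(R^2)$. Limits are taken along this sequence and constants are uniform along it. The ground state $Q$, the solitons $Q_a$ with parameter $a=(\theta,y_0,b)$, and their scale derivatives $Y_a$ are described in the Appendix. We write $f(v)=|v|^4v$, and $f'(v)$ for its real derivative.

\medskip\noindent\emph{Rescaling and localization in space.}
Put $v(y)=|\lambda|^{1/4}R^{-1/2}u(y/R)$ on $\T_R=\R/2\pi R\mathbb Z$. Then $\|v\|_2\le\|Q\|_{L^2(\R)}$. Moreover $v$ lies in the range $E$ of the projection $P$ onto the frequencies $|k|\le\Lambda:=N/R$. We set $P^\perp=1-P$. The law of $v$ has the form $\psi^2e^{-\mathcal H/T}dv$ on a ball of $E$, where
\[
\mathcal H(v)=\tfrac12\|v'\|_2^2-\tfrac16\|v\|_6^6,\qquad T=|\lambda|^{1/2}R^{-2},
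\]
and $\psi$ is a multiple of $Fe^{-\|u\|_2^2/4}$. In this section $s$ denotes $2\nabla\psi/\psi$. We have
\[
\E\|s\|_2^2=o(R^2),\qquad c\le\|v\|_6\le C\ \text{ on }\operatorname{supp}\psi. \tag{4.1}
\]
In particular $\|v\|_\infty\ge c$, and so $\Lambda\ge c$ by Bernstein's inequality. The operator $G=(1-\partial_y^2)^{-1}P$ is uniformly bounded from $H^{-1}$, and hence from $L^q$ for $1\le q\le2$, into $H^1\subset L^6$. By M.~Riesz's theorem it is also uniformly bounded on $L^6$.

By (3.3), $\E\|w\|_{H^1}^2\le CR^2$ before rescaling. Thus with probability at least $1/2$,
\[
|v(y)-v(y')|\le C|y-y'|^{1/2}+CR^{-1/2}\qquad\text{for all }y,y' .
\]
Fix a small $\ell$ and a smooth bump $\phi_0\ge0$ supported in $[0,\ell]$. Let $\phi_j$ run through the functions $i^m\phi_0(\cdot-n\ell)$ with $0\le m\le3$ and $0\le n\le2\pi R/\ell$. On the above event, $\ip{\phi_j}v\ge2c_1$ for some $j$, where $c_1>0$ is fixed.

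Let $\chi_j=\chi(\ip{\phi_j}v)$, where $\chi$ is smooth, vanishes below $c_1$ and equals $1$ above $2c_1$. Since $\sum_j\ip{\phi_j}v^2\le C$, a bounded number of the $\chi_j$ are nonzero at each $v$. Therefore
\[
\sum_j\E\chi_j^2\ge\tfrac12,\qquad\sum_j\E\|\chi_js+2\nabla\chi_j\|_2^2\le C\,\E(1+\|s\|_2^2).
\]
For a suitable $j$ we may thus replace $\psi$ by a normalized multiple of $\chi_j\psi$ and retain (4.1). After a translation and a rotation of the phase, $\ip{\phi_0}v\ge c_1$ on $\operatorname{supp}\psi$.

\medskip\noindent\emph{An approximate stationary equation.}
Let $\phi\in E$ be any function with $\|\phi\|_{H^2}\le C$ and $\ip\phi v\ge c$ on $\operatorname{supp}\psi$; one example is $P\phi_0$. Define
\[
\omega(v)=-\frac{\ip\phi{\nabla\mathcal H(v)}}{\ip\phi v},\qquad
\xi(v)=\nabla\mathcal H(v)+\omega v=-v''+\omega v-Pf(v). \tag{4.2}
\]
On $\operatorname{supp}\psi$, the bounds on $\|v\|_2$ and $\|v\|_6$ give $|\omega|\le C$. They also show that the derivatives $d\omega:H^1\to\R$ and $d\xi:H^1\to H^{-1}$ with respect to $v$ are uniformly bounded.

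Let $X$ be a vector field on $E$, smooth near $\operatorname{supp}\psi$. The field $\tilde X=X-\phi\ip Xv/\ip\phi v$ is tangent to spheres, and $\ip{\tilde X}{\nabla\mathcal H}=\ip X\xi$. The divergence theorem has no boundary term and gives $\E\ip X\xi=T\,\E(\dv\tilde X+\ip{\tilde X}s)$. Hence
\[
\bigl|\E\ip X\xi-T\,\E\dv X\bigr|\le CT\,\E\bigl(\|dX[\phi]\|_2+\|X\|_2(1+\|s\|_2)\bigr). \tag{4.3}
\]

\begin{lemma}
$\E\|G\xi\|_6^2\le CR^{-5/3}$.
\end{lemma}

\begin{proof}
Let $\eta=G\xi$, $h=(R^{-6}+\|\eta\|_6^6)^{1/6}$ and $X=h^{-4}Gf(\eta)$. Then $\ip X\xi\ge h^2-R^{-2}$ and $\|X\|_2\le Ch$. Also $dX=GJG\,d\xi$, where $J$ is the Hessian of the convex function $\eta\mapsto h^2/2$. As quadratic forms, $0\le J\le5h^{-4}|\eta|^4$. In particular $J$ is bounded from $L^6$ to $L^{6/5}$, so $\|dX[\phi]\|_2\le C$.

The operator $G^{1/2}d\xi\,G^{1/2}$ is uniformly bounded on $L^2$, and the kernel of $G$ is uniformly bounded on the diagonal. Therefore
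\[
|\dv X|\le C\Tr(G^{1/2}JG^{1/2})\le Ch^{-4}\int_{\T_R}|\eta|^4\le CR^{1/3}.
\]
Now (4.3) and (4.1) give $\E h^2\le CR^{-5/3}+CR^{-1}(\E h^2)^{1/2}$, which implies the claim.
\end{proof}

\noindent\emph{Reduction to a neighbourhood of $Q$.}
Take $\phi=P\phi_0$. By Lemma 4, the set $\mathcal A=\{v\in\operatorname{supp}\psi:\|G\xi\|_6\le R^{-1/2}\}$ has probability tending to $1$. Choose any $v\in\mathcal A$ for each term of the sequence. Then
\[
v-G\xi=G\bigl(f(v)+(1-\omega)v\bigr)
\]
is bounded in $H^1$. Regard $v$ as a function on $[-\pi R,\pi R]$. Along a subsequence, $\omega\to\omega_*$, $\Lambda\to\Lambda_*\in(0,\infty]$, and $v\to v_*\in H^1(\R)$ weakly in $L^2$ and locally in $L^6$.

We have $\ip{\phi_0}{v_*}\ge c_1$ and $\|v_*\|_2\le\|Q\|_2$. Testing against periodized Schwartz functions with compact Fourier support shows that $v_*$ satisfies (8.3) with parameters $\omega_*,\Lambda_*$. By Lemma 7 in the Appendix, $\Lambda_*=\infty$ and $v_*$ is a soliton. No mass is then lost in the limit, so the convergence is strong in $L^2$.

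Thus $\Lambda\to\infty$, and $\mathcal A$ approaches, uniformly in $L^2$, the compact family of solitons with $\ip{\phi_0}{Q_a}\ge c_1$ and $\|Q_a\|_6\le C$. From now on $Q_a$ and $Y_a$ also denote their periodizations on $\T_R$.

Fix $\delta>0$ and cover the family by finitely many $L^2$ balls of radius $\delta/4$ centred on it. Along a subsequence, one of the doubled balls has probability bounded below. Multiply $\psi$ by a Lipschitz cutoff equal to $1$ on that ball and supported in its double, and normalize. This preserves (4.1). Finally we translate, rotate the phase and change $R$ by a bounded factor, so that the centre becomes $Q$. We obtain
\[
\|v-Q\|_2\le\delta,\qquad\|v\|_2\le\|Q\|_{L^2(\R)},\qquad\|v\|_6\le A \tag{4.4}
\]
on $\operatorname{supp}\psi$, where $A$ does not depend on $\delta$. Henceforth we take $\phi=PQ$ in (4.2).

\medskip\noindent\emph{The force on the soliton.}
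For small $\delta$ and large $R$, the implicit function theorem gives the usual modulation decomposition (cf.\ \cite{W2})
\[
v=Q_a+\eps,\qquad\eps\perp iQ_a,\ Q_a',\ Y_a .
\]
The parameter $a=a(v)$ is smooth, with derivative uniformly bounded on $L^2$, and $|a-(0,0,1)|+\|\eps\|_2\le C\delta$. Let $P_1$ be the projection onto $|k|\le1$.

\begin{lemma}
Given $A$, there are $\delta,\tau,C>0$ with the following property. If $R,\Lambda\ge1/\delta$ and $v\in E$ satisfies (4.4), then $X(v)=PY_a-\tau P_1\eps$ satisfies
\[
\ip X\xi\ge-C\|G\xi\|_6^2-Ce^{-R}.
\]
\end{lemma}

\begin{proof}
The identities (8.2) hold on $\T_R$ up to errors $O(e^{-R})$ in every $L^q$. Put
\[
\kappa=\omega-b^2,\qquad r=\|\eps\|_6+|\kappa|,\qquad\mathcal N=f(v)-f(Q_a)-f'(Q_a)\eps .
\]
We have $|\mathcal N|\le C(|Q_a|^3|\eps|^2+|\eps|^5)$ and $\|\eps\|_5^5\le\|\eps\|_2^{1/2}\|\eps\|_6^{9/2}$. Hence
\[
\|\mathcal N\|_1\le C\delta^{1/2}r,\qquad\|\mathcal N\|_{6/5}\le Cr^2. \tag{4.5}
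\]
With $\mathcal L_a=-\partial_y^2+b^2-f'(Q_a)$,
\[
\xi=\mathcal L_a\eps+\kappa v-\mathcal N+P^\perp f(v)+O(e^{-R}). \tag{4.6}
\]

We first show that, for $\delta$ small enough,
\[
r\le C\bigl(\|G\xi\|_6+\|P^\perp Q_a\|_6+e^{-R}\bigr). \tag{4.7}
\]
Apply $G$ to (4.6) and use $P^\perp\eps=-P^\perp Q_a$. This gives
\[
\eps-Gf'(Q_a)\eps+\kappa GQ_a=G\xi-P^\perp Q_a+G\mathcal N-(\omega-1)G\eps+O(e^{-R}). \tag{4.8}
\]
Suppose that (4.7) fails along a sequence with $\delta\to0$ and $C\to\infty$. Then $\|f(v)-f(Q)\|_1\to0$ by interpolation, so $\omega\to1$ by (4.2). In view of (4.5), the right side of (4.8) is $o(r)$ in $L^6$.

Pass to a subsequence on which $\kappa/r\to\kappa_*$ and $\eps/r\to\eps_*$ weakly in $L^6(\R)$. In the limit, $\mathcal L\eps_*+\kappa_*Q=0$ and $\eps_*\perp iQ,Q',Y$. The equation shows that $\eps_*\in H^2(\R)$. By (8.2), $\eps_*-\kappa_*Y/2$ lies in $\ker\mathcal L=\operatorname{span}(iQ,Q')$. Orthogonality forces $\eps_*=0$ and $\kappa_*=0$. By Rellich's theorem and the decay of $Q$, it follows that $f'(Q_a)\eps/r\to0$ in $H^{-1}$. Then (4.8) gives $\|\eps\|_6/r\to0$, which contradicts the definition of $r$. This proves (4.7).

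Next we pair (4.6) with $Y_a$. The mass constraint and (8.2) give
\[
\ip{Y_a}{\mathcal L_a\eps}=-2b^2\ip{Q_a}\eps+O(e^{-R})\ge b^2\|\eps\|_2^2-Ce^{-R}.
\]
Also $\ip{Y_a}v=O(e^{-R})$ and $|\ip{Y_a}{\mathcal N}|\le Cr^2$.

The truncation term has a favourable sign. Let $\Gamma=\|P^\perp Q_a\|_{H^{3/2}}$. By the Appendix, $\hat Y_a(k)=m(k/b)\hat Q_a(k)$, where $c|k|\le m(k/b)\le C|k|$ for $|k|>\Lambda$. Since $f(Q_a)=(b^2-\partial_y^2)Q_a+O(e^{-R})$ and $H^{1/2}\subset L^6$,
\[
\ip{P^\perp Y_a}{f(Q_a)}\ge c\Gamma^2-Ce^{-R},\qquad\|P^\perp Y_a\|_6\le C\Gamma,\qquad\|P^\perp Q_a\|_6\le C\Gamma/\Lambda .
\]
As $\|f(v)-f(Q_a)\|_{6/5}\le Cr$, we conclude that
\[
\ip{PY_a}\xi=\ip{Y_a}\xi\ge\tfrac12\|\eps\|_2^2+c\Gamma^2-Cr^2-Ce^{-R}.
\]

Finally $\|P_1\eps\|_{H^2}\le C\|\eps\|_2$, so (4.5) and (4.6) give $|\ip{P_1\eps}\xi|\le C(\|\eps\|_2^2+r^2+e^{-R})$. For small $\tau$ we obtain
\[
\ip X\xi\ge c\Gamma^2-Cr^2-Ce^{-R}.
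\]
Insert (4.7). The resulting term $C\Gamma^2/\Lambda^2$ is absorbed by $c\Gamma^2$ when $\delta$ is small.
\end{proof}

\begin{proof}[End of the proof of the Proposition]
Choose $\delta$ in (4.4) as in Lemma 5. Lemmas 4 and 5 give
\[
\E\ip X\xi\ge-CR^{-5/3}.
\]
On the other hand, $X=-\tau P_1v+(PY_a+\tau P_1Q_a)$. The bracket depends on $v$ only through the three parameters $a(v)$, so its divergence is bounded. The real rank of $P_1$ is at least $2R$. Hence $\dv X\le-2\tau R+C$, while $X$ and $dX$ are bounded in $L^2$. By (4.3) and (4.1),
\[
\E\ip X\xi\le T\bigl(-2\tau R+o(R)\bigr)\le-cR^{-1}.
\]
The two bounds are incompatible for large $R$.
\end{proof}

\section{Exponential relaxation}

We need a weak form of the Poincar\'e inequality. In case (c), $D$ and $I$ are understood with the $H^{-1}$ norm until the end of the proof of Theorem 1.

\begin{lemma}
In cases (a)--(c), (3.1) holds, and for each $\delta>0$ there is $C_\delta$ such that
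\[
\Var_{\mu_N}F\le C_\delta D(F)+\delta\sup|F|^2 \tag{5.1}
\]
for all $N$ and all bounded Lipschitz $F$.
\end{lemma}

\begin{proof}
We first prove (3.1) in case (b). Let $U=\|u\|_6^6$. Choose $\chi\in C_c^\infty(-1,1)$ with $\sum_j\chi(t-j)^2=1$, and put $\chi_j=\chi(\log U-j)$. Note that $\|\nabla\log U\|_2^2\le36\|u\|_\infty^4/U$. For large $j_0$, the Proposition applied to each $F\chi_j$ with $j\ge j_0$ gives
\[
\E U\le e^{j_0}+C\sum_{j\ge j_0}D(F\chi_j)\le e^{j_0}+CI+Ce^{-j_0}\,\E\|u\|_\infty^4 .
\]
By (3.3) the last term can be absorbed when $j_0$ is large. We obtain the Hardy inequality $\E U\le C(1+I)$, and (3.3) then yields (3.1).

So (3.1) holds in all three cases. We have the identity
\[
S(\rho|\mu_N)=S(\rho|\gamma_N)+\E V_N+\log Z_N. \tag{5.2}
\]
Taking $F=1$, we find
\[
S(\mu_N|\gamma_N)+|\log Z_N|\le C, \tag{5.3}
\]
and, for $d=1$, also $\int\|u\|_\infty^4\,d\mu_N\le C$.

Let $d=1$. The convex set $K=\{u\in\Omega_N:\|u\|_\infty\le A\}$ satisfies $\mu_N(K^c)\le CA^{-4}$. On $K$, the Hessian of $H_N+p|\lambda|A^{p-2}\|u\|_2^2$ is at least $1$, and the added term is bounded. As in \cite{BBD,LLT}, convexity and the Holley--Stroock perturbation lemma \cite{BGL} give a Poincar\'e inequality for $\mu_N(\cdot\,|K)$, with a constant $C_A$ independent of $N$. Hence $\Var_{\mu_N}F\le C_AD(F)+CA^{-4}\sup|F|^2$.

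Let $d=2$. We use the Maurey--Pisier rotation. Take $u,\tilde u$ independent with law $\gamma_N$, and put $u_\theta=u\cos\theta+\tilde u\sin\theta$. For each $\theta$, the fields $u_\theta$ and $\partial_\theta u_\theta$ are again independent with law $\gamma_N$. Let $K=\{\sup_\theta|V_N(u_\theta)|\le A\}$.

Since $V_N(u_\theta)$ is a trigonometric polynomial of degree at most $p$ in $\theta$, its supremum is at most $C\int_0^{2\pi}|V_N(u_\theta)|\,d\theta$, which has bounded mean. So $\gamma_N^{\otimes2}(K^c)\le C/A$. By (5.3) and the entropy inequality, $\mu_N^{\otimes2}(K^c)\le C/\log A$. On $K$ we integrate $\partial_\theta F(u_\theta)$ over $[0,\pi/2]$ and use (5.3) again:
\[
\int_K|F(u)-F(\tilde u)|^2d\mu_N^{\otimes2}\le Ce^{2A}\int_{\{V_N\le A\}}\|\nabla F\|_{H^{-1}}^2\,d\gamma_N\le Ce^{3A}D(F).
\]
In both cases (5.1) follows on taking $A$ large.
\end{proof}

\begin{proof}[Proof of Theorem 1]
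By (3.1), (5.2) and (5.3),
\[
\int F^2\log F^2\,d\mu_N\le C(1+D(F))\qquad\text{when }\int F^2d\mu_N=1. \tag{5.4}
\]
It remains to remove the additive constant, which is done by a standard argument (cf.\ \cite{RW}). Let $F$ have mean $0$ and variance $1$, with $D(F)\le1$. By (5.4) there is a fixed $M$ with $\int_{|F|>M}F^2d\mu_N\le1/16$. The truncation of $F$ at $\pm M$ then has variance at least $9/16$. Applying (5.1) to it with $\delta=1/(16M^2)$ gives $D(F)\ge1/(2C_\delta)$.

Thus $\Var_{\mu_N}F\le CD(F)$ for all $F$. By Rothaus' lemma \cite[Sect.~5.1]{BGL}, a Poincar\'e inequality and (5.4) imply (2.1), with a constant depending only on theirs.
\end{proof}

\begin{proof}[Proof of the Corollary]
The Hamiltonian part of $L_N$ is a vector field that preserves $\mu_N$ and is tangent to spheres. It therefore drops out of the following identities for $g=e^{-tL_N}g_0$:
\[
\frac d{dt}\Var_{\mu_N}g=-2\nu D(g),\qquad\frac d{dt}\int g\log g\,d\mu_N=-4\nu D(\sqrt g).
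\]
The second is for probability densities, and for $d=2$ both are justified by cutoffs in $\|u\|_2$. Now use (2.1), its linearization $c\Var_{\mu_N}g\le D(g)$, and Gronwall's lemma.
\end{proof}

\section{Collapse and slow relaxation}

\begin{proof}[Proof of Theorem 2]
We show that a typical field has a single peak of width $1/N$, and use the position of the peak as a test function. Let $M=N^{p/2-1}\ge N^2$.

First, $\min_{\Omega_N}H_N\le-cM$ for large $N$. To see this, periodize $N^{1/2}g(Nx)$, where $g\ne0$ is a Schwartz function with $\|g\|_2^2<B$ and Fourier support in $[-1,1]$. For $p>6$ any such $g$ will do. For $p=6$ we need $3\|g'\|_2^2<|\lambda|\|g\|_6^6$. Since $|\lambda|B^2>\|Q\|_2^4$, this is achieved by approximating a multiple of $Q$ and dilating.

The Lipschitz constant of $H_N$ on $\Omega_N$ is at most $CN^p$. Contracting $\Omega_N$ by the factor $N^{-p}$ towards a minimizer gives a set of relative volume at least $e^{-CN\log N}$ on which $H_N\le\min H_N+C$. Hence, for a suitable $C$,
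\[
\mathcal G=\{H_N\le\min H_N+CN\log N\}\qquad\text{satisfies}\qquad\mu_N(\mathcal G^c)\le e^{-N}.
\]
On $\mathcal G$ we have $\|u\|_p^p\ge cM$, and therefore $\|u\|_\infty^2\ge4c_0N$ for some $c_0>0$. On all of $\Omega_N$, $\|u\|_\infty\le CN^{1/2}$ and $\|u'\|_\infty\le CN^{3/2}$.

We claim that for $u\in\mathcal G$ the set $\{|u|^2\ge c_0N\}$ has diameter at most $C/N$. Let $x_1,x_2$ belong to it, at distance $\ell\ge\pi/N$. Put $k=\lfloor\pi/\ell\rfloor$ and
\[
\alpha(x)=\tfrac14\bigl(\cos k(x-x_1)-\alpha_0\bigr),
\]
where $\alpha_0\in[-1,1]$ is chosen so that $\int\alpha|u|^2=0$. Then $|\alpha|\le1/2$, and $|\alpha|\ge1/8$ at $x_1$ or at $x_2$. Hence $\int\alpha^2|u|^p\ge cM$.

The functions $u_\pm=(1\pm\alpha)^{1/2}u$ have the same mass as $u$, and
\[
\tfrac12\sum_\pm\|u_\pm\|_{H^1}^2\le\|u\|_{H^1}^2+Ck^2,\qquad\tfrac12\sum_\pm\|u_\pm\|_p^p\ge\|u\|_p^p+cM .
\]
Write $(1\pm\alpha)^{1/2}=\sum_jc_j^\pm e^{ijkx}$, where $\sum_j|j||c_j^\pm|\le C$. The function $(1-P_N)(e^{ijkx}u)$ has at most $|j|k$ Fourier modes. So $\|(1-P_N)u_\pm\|_\infty\le Ck^{1/2}$, and by convexity
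\[
\|P_Nu_\pm\|_p^p\ge\|u_\pm\|_p^p-Ck^{1/2}\|u\|_{p-1}^{p-1}\ge\|u_\pm\|_p^p-C(k/N)^{1/2}M .
\]
Since $P_Nu_\pm\in\Omega_N$, their energies are at least $\min H_N$. It follows that
\[
cM\le C\bigl(N\log N+k^2+(k/N)^{1/2}M\bigr).
\]
For large $N$ this forces $k\ge cN$, which proves the claim.

Let $h_u=(|u|^2/N-c_0)_+^2$. On $\mathcal G$ we have $\int h_u\ge2c_1/N$ for some $c_1>0$. Define
\[
F_0(u)=\frac{\int e^{ix}h_u\,dx}{\max(\int h_u\,dx,\ c_1/N)} .
\]
The derivative of $u\mapsto h_u$, from $L^2$ to $L^1$, has norm at most $C/N$. Hence $\|\nabla F_0\|_2\le C$. On $\mathcal G$, the claim gives $|e^{ix}-F_0|\le C/N$ on the support of $h_u$. There we have $|F_0|\ge1/2$ and $\|\nabla F_0\|_2\le C/N$.

By translation invariance, the law of $F_0$ is invariant under rotations of $\mathbb C$. Normalizing $\operatorname{Re}F_0$ therefore gives a function $F$ with mean $0$, variance $1$ and $D(F)\le CN^{-2}$. This bounds the gap.

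Finally, $F$ is invariant under $u\mapsto e^{i\theta}u$. So the divergence free field $i\nabla F$ is tangent to spheres, and for every $g$,
\[
\Bigl|\int F\ip{i\nabla H_N}{\nabla g}\,d\mu_N\Bigr|
=\Bigl|\int g\ip{\nabla H_N}{i\nabla F}\,d\mu_N\Bigr|
=\Bigl|\int\ip{\nabla g}{i\nabla F}\,d\mu_N\Bigr|\le\sqrt{D(F)D(g)} .
\]
(One first mollifies $F$ with a radial kernel, which preserves the invariance.) For $g_t=e^{-tL_N}F$ we have $2\nu\int_0^\infty D(g_t)\,dt\le1$. Consequently
\[
\int Fg_t\,d\mu_N\ge1-(1+\nu)\int_0^t\sqrt{D(F)D(g_{t'})}\,dt'\ge1-(1+\nu)\sqrt{\frac{tD(F)}{2\nu}} .\qedhere
\]
\end{proof}

\section{The limit $N\to\infty$}

Let $\gamma$ be the free field, with covariance $(1-\Delta)^{-1}$. In cases (a)--(c), the functions
\[
G_N(u)=e^{-V_N(P_Nu)}\,\mathbf 1_{\Omega_N}(P_Nu)
\]
converge in $\gamma$-probability to a function $G_\infty$. For $d=1$ this is immediate. For $d=2$ it follows from the convergence of the Wick powers in $L^2(\gamma)$ \cite{OT}.

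By (5.3), the integrals $\int G_N\,d\gamma$ are bounded above and away from zero, and the $G_N$ are uniformly integrable. After normalization, $G_N\gamma$ thus converges in total variation to the Gibbs measure $\mu\propto G_\infty\gamma$. Passing to the limit in (2.1), we obtain
\[
\int F^2\log F^2\,d\mu\le\frac2c\int\|\nabla F\|_2^2\,d\mu\qquad\text{when }\int F^2d\mu=1,
\]
for every $C^1_b$ function $F$ of finitely many Fourier modes. In case (c) the $H^{-1}$ norm may again be used.

This answers the question of \cite{LLT} for all parameters at which the focusing measure exists. Normalizability was never assumed, so the argument also reproves the endpoint result of \cite{OST}. We do not address the convergence of the processes themselves.

\section{Appendix: The ground state}

The function $Q(y)=3^{1/4}(\cosh2y)^{-1/2}$ solves $-Q''+Q=Q^5$ on $\R$, and $\|Q\|_2^4=3\pi^2/4$. For $a=(\theta,y_0,b)$ with $b>0$, put
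\[
Q_a(y)=e^{i\theta}b^{1/2}Q(b(y-y_0)),\qquad Y_a=b\,\partial_bQ_a,\qquad\mathcal L_a=-\partial_y^2+b^2-f'(Q_a).
\]
The subscript is dropped when $a=(0,0,1)$. The sharp Gagliardo--Nirenberg inequality of Sz.-Nagy (see \cite{W1,OST}) states that for $v\in H^1(\R)$,
\[
\|v\|_6^6\le3\bigl(\|v\|_2/\|Q\|_2\bigr)^4\|v'\|_2^2, \tag{8.1}
\]
with equality only for multiples of the $Q_a$. Scaling, and differentiation in $b$, give
\[
-Q_a''+b^2Q_a=f(Q_a),\quad\|Q_a\|_2=\|Q\|_2,\quad\mathcal L_aY_a=-2b^2Q_a,\quad\ip{Y_a}{Q_a}=0. \tag{8.2}
\]
The operator $\mathcal L$ acts on real and imaginary parts as two Schr\"odinger operators on the line, whose eigenvalues are simple. Its kernel in $H^2$ is therefore spanned by $Q'$ and $iQ$. These two functions and $Y$ are mutually orthogonal.

The Fourier transform of $Q$ is a beta integral, equal to a multiple of $|\Gamma(\frac{1+ik}4)|^2$. By the product formula for the Gamma function,
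\[
\hat Q(k)=\hat Q(0)\prod_{j\ge0}\Bigl(1+\frac{k^2}{(4j+1)^2}\Bigr)^{-1}.
\]
Thus $\hat Q$ has no zeros, and $\hat Y_a(k)=m(k/b)\hat Q_a(k)$, where
\[
m(k)=-\frac12+\sum_{j\ge0}\frac{2k^2}{k^2+(4j+1)^2}\sim\frac{\pi|k|}4\qquad(|k|\to\infty).
\]
By Poisson summation, the same relation holds between the Fourier coefficients of the periodizations.

The last lemma shows that truncation creates no stationary states at or below the critical mass.

\begin{lemma}
Let $\omega\in\R$ and $0<\Lambda\le\infty$, and let $P$ be the projection onto $|k|\le\Lambda$ in $L^2(\R)$. Suppose that $v\in H^1(\R)$, $0<\|v\|_2\le\|Q\|_2$ and
\[
v=Pv,\qquad-v''+\omega v=Pf(v). \tag{8.3}
\]
Then $\Lambda=\infty$ and $v=Q_a$ for some $a$.
\end{lemma}

\begin{proof}
Suppose $\Lambda<\infty$. Pairing (8.3) with $v$ shows that $\omega+\Lambda^2>0$. Let $g$ be the unitary Fourier transform of $f(v)\in L^1$. It is continuous, and $\hat v=g/(k^2+\omega)$ near the ends of $(-\Lambda,\Lambda)$.

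For $t>0$ let $v_t=t^{-1}\sin(ty)v'+\frac12\cos(ty)v$, so that
\[
\hat v_t(k)=\frac1{2t}\bigl[(k-\tfrac t2)\hat v(k-t)-(k+\tfrac t2)\hat v(k+t)\bigr].
\]
Pair the equation $-v''+\omega v-f(v)=-P^\perp f(v)$ with $v_t$ and integrate by parts:
\[
\int\cos(ty)\Bigl(|v'|^2-\frac13|v|^6+\frac{t^2}4|v|^2\Bigr)dy=-\operatorname{Re}\int_{\Lambda<|k|<\Lambda+t}\hat v_t\,\bar g\,dk .
\]
Letting $t\to0$, we get
\[
\|v'\|_2^2-\frac13\|v\|_6^6=-\frac\Lambda2\,\frac{|g(\Lambda)|^2+|g(-\Lambda)|^2}{\Lambda^2+\omega}\le0 .
\]
So equality holds in (8.1), and $v$ is a multiple of some $Q_a$. This is impossible, because $\hat Q$ has no zeros.

Hence $\Lambda=\infty$. The first integrals $|v'|^2-\omega|v|^2+\frac13|v|^6$ and $\operatorname{Im}(\bar vv')$ of the differential equation vanish. At a maximum of $|v|$ we therefore have $v'=0$ and $|v|^4=3\omega$. Uniqueness for the initial value problem gives $v=Q_a$ with $b=\sqrt\omega$.
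\end{proof}

\end{document}
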